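\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\title{Cartan subalgebras of crossed product von Neumann algebras arising from Bernoulli extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\T}{\mathcal T}
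\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\eL}{\mathcal L}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $G$ be a nonamenable group, $G\curvearrowright X$ a Bernoulli shift and $G\curvearrowright Z$ any ergodic pmp action. We prove that $L^\infty(Y)\rtimes G$ has a unique Cartan subalgebra, up to unitary conjugacy, for every free factor $Y$ of $Z\times X$ that is not measurable with respect to $Z$. This applies to all free factors of Bernoulli shifts, all ergodic actions with a Bernoulli direct factor, and all ergodic finite range Gibbs measures. The case $Y=X$ is Popa's conjecture, recently proved by Zhao. It follows that, for property (T) groups, weak Pinsker entropy is an invariant of the crossed product. The result comes from a dichotomy for normalizers of abelian subalgebras of $L^\infty(Z\times X)\rtimes G$, which assumes neither weak compactness nor weak amenability.
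\end{abstract}

\section*{Introduction}

Every factor $G\curvearrowright Y$ of a pmp action $G\curvearrowright X$ determines an intermediate von Neumann algebra
\[
\eL(G)\subseteq L^\infty(Y)\rtimes G\subseteq L^\infty(X)\rtimes G .
\]
One would like to reverse this passage from dynamics to algebras. A first question is whether all intermediate algebras arise in this way. Chifan--Das showed that they do for compact actions of icc groups \cite{CD20}, and Chifan--Flood for weakly compact actions of non-inner amenable groups \cite{CF26}. A second question is whether the abstract algebra $L^\infty(Y)\rtimes G$, with no distinguished copy of $\eL(G)$, still determines $L^\infty(Y)$. For free ergodic actions this is the problem of uniqueness of the Cartan subalgebra, and it is the subject of this paper.

Weak compactness was introduced by Ozawa--Popa to attack the second question \cite{OP07}. They derived it from an approximation property of $G$, and the theorems of Popa--Vaes for arbitrary actions \cite{PV11,PV12} likewise rely on weak amenability. Popa conjectured that for Bernoulli shifts nonamenability of $G$ should suffice \cite{Po13}. Weakly compact Cartan subalgebras were excluded in \cite{BIP18}, and the conjecture was proved very recently by Zhao \cite{Zh26}.

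We show that the Cartan subalgebra is unique as soon as the action depends at all on some independent identically distributed randomness, however the rest of the action behaves.

\begin{introthm}\label{A}
Let $G$ be a countable nonamenable group, let $G\curvearrowright X=X_0^G$ be a Bernoulli shift, and let $G\curvearrowright Z$ be any ergodic pmp action, possibly trivial. Let $G\curvearrowright Y$ be a free factor of $G\curvearrowright Z\times X$ such that $L^\infty(Y)\not\subseteq L^\infty(Z)$. Then $L^\infty(Y)$ is the unique Cartan subalgebra of $L^\infty(Y)\rtimes G$, up to unitary conjugacy.
\end{introthm}

\noindent The base $X_0$ is always a nontrivial standard probability space. The conclusion fails for amenable groups \cite{Pac85}. It also fails for $Y=Z$, for instance for certain profinite actions of $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ \cite{OP08}.

Call an invariant probability measure on $K^G$, where $2\le|K|<\infty$, a \emph{finite range Gibbs measure} if the conditional law of one coordinate given the others is strictly positive and depends on finitely many of them. All invariant Ising and Potts states on Cayley graphs at positive temperature are examples.

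\begin{introcor}\label{B}
For every countable nonamenable group, the following actions give $\mathrm{II}_1$ factors with a unique Cartan subalgebra, up to unitary conjugacy:
\begin{enumerate}
\item all free factors of Bernoulli shifts;
\item all products of an ergodic pmp action with a Bernoulli shift;
\item all ergodic finite range Gibbs measures.
\end{enumerate}
\end{introcor}

The \emph{weak Pinsker entropy} of an action is the supremum of the base entropies of its Bernoulli direct factors, and is zero if there are none. Bowen and Tucker-Drob \cite{BTD18} proved that it is an orbit equivalence invariant of the free pmp actions of any group satisfying the conclusion of Popa's cocycle superrigidity theorem for Bernoulli shifts. Infinite property (T) groups and nonamenable products of two infinite groups are of this kind \cite{Po05,Po06}.

\begin{introcor}\label{C}
Let $G$ be a nonamenable group as in the preceding paragraph. Any two free ergodic pmp actions of $G$ with isomorphic crossed products have the same weak Pinsker entropy.
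\end{introcor}

For Bernoulli shifts we can answer both of the opening questions.

\begin{introcor}\label{D}
Let $G$ be a nonamenable icc group and $G\curvearrowright X$ a Bernoulli shift. Every von Neumann algebra $\eL(G)\subsetneq\N\subseteq L^\infty(X)\rtimes G$ equals $L^\infty(Y)\rtimes G$ for a factor $Y$ of $X$, and $L^\infty(Y)$ is its unique Cartan subalgebra, up to unitary conjugacy.
\end{introcor}

These results follow from a theorem on subalgebras that need be neither regular nor maximal abelian.

\begin{introthm}\label{E}
Let $G\curvearrowright X$ be a Bernoulli shift and $G\curvearrowright Z$ any pmp action. Let $\D\subseteq L^\infty(Z\times X)\rtimes G$ be an abelian von Neumann subalgebra, and let $\N$ be generated by a group of unitaries normalizing $\D$. Assume that either
\begin{enumerate}
\item[(a)] $\N$ contains $\eL(H)$ for some nonamenable subgroup $H\le G$, or
\item[(b)] $G$ is exact and $\N$ has no amenable direct summand.
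\end{enumerate}
Then $\D\prec L^\infty(Z\times X)$ or $\N\prec L^\infty(Z)\rtimes G$.

In particular, if $G$ is exact, then $L(\mathcal R)$ has a unique Cartan subalgebra, up to unitary conjugacy, for every ergodic nonamenable subrelation $\mathcal R$ of the orbit relation of $G\curvearrowright X$.
\end{introthm}

The plan of the proof is due to Zhao \cite{Zh26}. One studies the joint spectral measure of two abelian algebras, uses likelihood ratios, return counts and orbit averages to show that its relative square is absolutely continuous, and passes to weak compactness through a compression estimate proved with truncated martingales. The argument in \cite{Zh26} uses the zero-one laws available for a Cartan subalgebra of the whole Bernoulli crossed product, and it compares spectral measures with invariant product measures. Neither is possible here: $\D$ is not regular, and its position relative to $L^\infty(Z)$ is arbitrary. Two ingredients overcome this. The first is an operator inequality (Lemma \ref{barrier}) which holds pointwise over the base, and leads to a structure theorem for bimodules (Theorem \ref{wandering}). The second is the use of the F\"ollmer drift to locate information in $G$ (Section \ref{sec:ac}), which works under a mere nonsingular action of the normalizer. No result of \cite{Zh26} is assumed.

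\section{Spectral gap}\label{sec:gap}

Tracial von Neumann algebras have separable predual and inclusions are unital. Recall from \cite{Po03} that $\cP\prec_\M\Q$ means any of the following equivalent conditions:
\begin{itemize}
\item $L^2(\M)$ contains a nonzero $\cP$-$\Q$ (equivalently, $\Q$-$\cP$) subbimodule of finite $\Q$-dimension;
\item there are $0\neq b\in\mathbb M_{1,k}(\M)$ and a $*$-homomorphism $\theta:\cP\to\mathbb M_k(\Q)$ with $ub=b\theta(u)$ for all $u\in\cP$;
\item no sequence of unitaries $u_n\in\cP$ satisfies $\|\E_\Q(au_na')\|_2\to0$ for all $a,a'\in\M$.
\end{itemize}
Two Cartan subalgebras of a $\mathrm{II}_1$ factor are unitarily conjugate if one intertwines into the other \cite[Theorem A.1]{Po01}.

We start with a standard form of Popa's spectral gap argument \cite{Po06}.

\begin{lemma}\label{gap}
Let $G\curvearrowright\B$ be a trace preserving action on an abelian von Neumann algebra, and let $\Gamma\subset\B\rtimes G$ be a group of unitaries such that $\Gamma''$ has no amenable direct summand. Let $\cH$ be a left $\B\rtimes G$-module and let $U_v$, $v\in\Gamma$, be unitary module maps of $\cH$. For a Bernoulli shift $X'$, let $\B\rtimes G$ act on $L^2_0(X')\otimes\cH$, with $G$ acting diagonally. If $\eta_n\in L^2_0(X')\otimes\cH$ satisfy $\|m\eta_n\|\le\|m\|_2$ for all $m\in\B\rtimes G$ and $\|v\eta_n-(1\otimes U_v)\eta_n\|\to0$ for all $v\in\Gamma$, then $\|\eta_n\|\to0$.
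\end{lemma}

\begin{proof}
Embed $L^2_0(X')$ in a multiple of $\ell^2(G)$. On $\ell^2(G)\otimes\cH$, the algebras $\ell^\infty(G)$ and $\B\rtimes G$ generate the injective algebra $\B\bar\otimes\mathbb B(\ell^2G)$, which commutes with all $1\otimes U_v$. Any cluster point of the vector functionals of $\eta_n$ on this algebra is $\Gamma$-central and at most $\tau$ on $\B\rtimes G$. It is therefore $\Gamma''$-central, and so it vanishes.
\end{proof}

\noindent\textbf{Setting for Sections \ref{sec:gap}--\ref{sec:wc}.} We take $X_0$ to be Wiener space, so that a point of $(X,\mu)$ is a family $x=(x_h(t))_{h\in G,\,0\le t\le1}$ of independent Brownian paths. Put $V=Z\times X$, with points $w=(z,x)$, and let $\A=L^\infty(V)$, $\M=\A\rtimes G$. Let $\A_s$ be generated by $z$ and the $x_h(t)$ with $t\le s$, and put $\M_s=\A_s\rtimes G$. We fix an abelian subalgebra $\D\subseteq\M$ and a countable group $\Gamma$ of unitaries normalizing it, and we assume that
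\begin{equation}\label{standing}
\D=\mathcal Z(\D'\cap\M),\qquad \D\not\prec_\M\A,\qquad \N:=\Gamma''\text{ satisfies (a) or (b) of Theorem \ref{E}.}
\end{equation}
In both cases $\N$ has no amenable direct summand.

Write $\D=L^\infty(\Delta)$ and $\Omega=V\times\Delta$, with points $\omega=(w,y)$. Fix numbers $c_g>0$ with $\sum_gc_g=1$, and define a probability measure $\lambda$ on $\Omega$ by
\[
\int a(w)d(y)\,d\lambda=\sum_{g\in G}c_g\,\tau(u_g^*au_gd),\qquad a\in\A,\ d\in\D .
\]
Its marginals are the given measures on $V$ and $\Delta$. The left action of $\A$ and the right action of $\D$ on $L^2(\M)$ generate $L^\infty(\Omega,\lambda)$. Left multiplication by $u_g$ and right multiplication by $v^*$ normalize this algebra, so the product action $G\times\Gamma\curvearrowright(\Omega,\lambda)$ is nonsingular. We denote its Radon--Nikodym cocycle by $r$, with the convention
\[
\int f(gv\omega)\,r(gv,\omega)\,d\lambda(\omega)=\int f\,d\lambda .
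\]
Let $\E_\Delta$ be the conditional expectation given $y$. Since $\Gamma$ preserves the measure on $\Delta$, we have $\E_\Delta(r(v,\cdot))=1$ for $v\in\Gamma$.

\begin{lemma}\label{ergodic}
We have $L^\infty(\Omega)^G=L^\infty(\Delta)$, and $\sum_{k\in G}r(k,\omega)=\infty$ almost everywhere.
\end{lemma}

\begin{proof}
A $G$-invariant function commutes with the left action of $\M$, so it is right multiplication by some $m\in\M$. It also commutes with the right action of $\D'\cap\M$, whence $m\in\D$.

If the second assertion fails, there is a non-null $U\subseteq\Omega$ with $\sum_k\lambda(kU)<\infty$. Then the $\A$-$\D$ bimodule $1_UL^2(\M)$ has $\A$-dimension
$\sum_k\langle1_Uu_k,u_k\rangle\le c_e^{-1}\sum_k\lambda(kU)<\infty$. This contradicts $\D\not\prec_\M\A$.
\end{proof}

\begin{lemma}\label{nomap}
Every positive $G$-equivariant linear map $\Theta:\ell^\infty(G)\to L^\infty(\Omega)^\Gamma$ is zero.
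\end{lemma}

\begin{proof}
The range of $\Theta$ commutes with the right action of $\N$, and $\Theta(1)\in\D\cap\N'$. In case (a), the functional $f\mapsto\langle\Theta(f)\hat1,\hat1\rangle$ is $H$-invariant. It is therefore zero, and $\Theta(1)=0$.

In case (b), suppose $\Theta\ne0$. Multiplying by a function of $\Theta(1)$, we may assume that $\Theta(1)=q$ is a nonzero projection. By exactness there are finite partitions of unity $(f_{n,k})_{k\in G}$ in $\ell^\infty(G)$ with $\|\sum_k|gf_{n,k}-f_{n,gk}|\|_\infty\to0$ for all $g$. Consider the isometries
\[
L^2(\M)q\to L^2(\M)\otimes\ell^2(G)\cong L^2(\M)\otimes_\A L^2(\M),\qquad \xi\mapsto\sum_k\Theta(f_{n,k})^{1/2}\xi\otimes\delta_k .
\]
They are $\A$-$\N$ bimodular and asymptotically intertwine each $u_g$. Their target is weakly contained in the coarse bimodule. Hence the representation of $(\A\rtimes_rG)\odot\N^{\rm op}$ on $L^2(\M)q$ is continuous for the minimal norm. For a binormal representation, this continuity passes from a weakly dense exact C$^*$-subalgebra to its weak closure \cite[Lemma 9.2.9]{BO08}. So $L^2(\M)q$ is weakly contained in the coarse $\M$-$\N$ bimodule. It contains the $\N$-central vector $q$, so $\N q$ is amenable, a contradiction.
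\end{proof}

Let $(\Omega^{(2)},\PP)$ be the relative product of two copies of $(\Omega,\lambda)$ over $\Delta$. Its points are pairs $\omega=(w,y)$, $\omega'=(w',y)$. The group $\Lambda=G\times\Gamma\times G$ acts on it, and for $\gamma=(g,v,g')$ the action and its Radon--Nikodym cocycle are
\[
\gamma(\omega,\omega')=(gv\omega,g'v\omega'),\qquad r^{(2)}(\gamma,\omega,\omega')=r(gv,\omega)\,r(g'v,\omega').
\]
From now on $g$ denotes the first coordinate of $\gamma$.

\begin{definition}
Let $\Xi$ be a standard Borel $\Lambda$-space with an equivariant map $\xi\mapsto(\omega,\omega')$ to $\Omega^{(2)}$. A sequence of probability measures $\K_n$ on $\Xi$ and Borel sets $C_n\subseteq\Xi$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(i)] Under $\K_n$, the law of $\omega$ is $\lambda$ and the law of $\omega'$ is absolutely continuous with respect to $\lambda$. The $\omega'$-marginals of $\K_n|_{C_n}$ are bounded by a fixed multiple of $\lambda$.
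\item[(ii)] Let $r_n(\gamma,\cdot)$ be the density of the absolutely continuous part of $\gamma^{-1}_*\K_n$ with respect to $\K_n$. For every $\gamma\in\Lambda$ we have $r_n(\gamma,\cdot)/r^{(2)}(\gamma,\cdot)\to1$ in $\K_n$-measure on $C_n$.
\end{enumerate}
\end{definition}

\begin{prop}\label{nolocation}
Let $(\K_n,C_n)$ be admissible. Suppose there are Borel maps $p_n:\Xi\to\operatorname{Prob}(G)$ such that, for every $\gamma\in\Lambda$,
\begin{equation}\label{equiv}
\|p_n(\gamma\xi)-gp_n(\xi)\|_1\to0\quad\text{in $\K_n$-measure on }C_n .
\end{equation}
Then $\K_n(C_n)\to0$.
\end{prop}

\begin{proof}
Take all limits along an arbitrary free ultrafilter. Call a sequence of sets $(B_n)$ \emph{good} if (ii) and \eqref{equiv} hold on $B_n$, and $u\mapsto\lim\int_{B_n}u(\omega')\,d\K_n$ is normal on $L^\infty(\Omega)$. The good sequences form a closed ideal in the ultraproduct of the measure algebras. So there is a largest one, say $(B_n)$, and it contains $(C_n)$.

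On the set $\{1/j\le r_n(\gamma,\cdot)\le j\}$, the map $\gamma$ distorts $\K_n$ by a factor at most $j$. By the cocycle identities for $r_n$ and $r^{(2)}$, the sequence $\gamma(B_n\cap\{1/j\le r_n(\gamma,\cdot)\le j\})$ is therefore good, and hence contained in $(B_n)$. Applying this to $\gamma$ and $\gamma^{-1}$ gives
\begin{equation}\label{change}
\lim\int_{B_n}\phi_n\,d\K_n=\lim\int_{B_n}(\phi_n\circ\gamma)\,r^{(2)}(\gamma,\cdot)\,d\K_n
\end{equation}
for uniformly bounded functions $\phi_n$ supported on a fixed set where $\log r^{(2)}(\gamma^{-1},\cdot)$ is bounded.

For $f\in\ell^\infty(G)$ and $u,u'\in L^\infty(\Omega)$ put
\[
\Psi(f,u,u')=\lim\int_{B_n}\langle f,p_n(\xi)\rangle\,u(\omega)\,u'(\omega')\,d\K_n(\xi).
\]
This is normal in $u$ and in $u'$. Define a positive map $\Theta:\ell^\infty(G)\to L^\infty(\Omega)$ by $\Psi(f,u,1)=\int\Theta(f)u\,d\lambda$. By \eqref{equiv} and \eqref{change} with $\gamma=(e,e,g')$, the density of $\Psi(f,u,\cdot)$ is $G$-invariant. Lemma \ref{ergodic} then gives
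\[
\Psi(f,u,u')=\Psi(f,u,\E_\Delta u')=\int\Theta(f)(\omega)\,u(\omega)\,u'(\omega')\,d\PP .
\]
Now \eqref{equiv} and \eqref{change} with $\gamma=(g,v,e)$ give $\Theta(gf)(gv\omega)=\Theta(f)(\omega)$. By Lemma \ref{nomap}, $\Theta=0$. Thus $\lim\K_n(B_n)=\Psi(1,1,1)=0$.
\end{proof}

\section{Absolutely continuous couplings}\label{sec:ac}

A \emph{conditional density} over a standard Borel space $E$ is a Borel function $L\ge0$ on $X\times E$ with $\int L(x,\mathsf e)\,d\mu(x)=1$ for all $\mathsf e\in E$. Given random variables $x$ and $\mathsf e$, we say that $x$ is \emph{absolutely continuous given} $\mathsf e$ if its conditional law is $L(\cdot,\mathsf e)\mu$ for such an $L$. In this section we show that, under $\PP$, $x$ is absolutely continuous given $(z,w')$.

We use the drift of a density, introduced by F\"ollmer \cite{Fo85}; see \cite{RY99} for the stochastic calculus. Fix a probability measure on $E$ dominating the countably many laws under consideration, and include $\mathsf e$ in the $\sigma$-algebra at time zero. The martingale with terminal value $L$ can be written as $L_t=1+\sum_h\int_0^t\ell_h\,dx_h$. On $\{L>0\}$ it stays positive, and the \emph{drift} $\beta=(\ell_h(t)/L_t)_{t,h}$ belongs to $L^2([0,1]\times G)$. There we have
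\[
L=\mathcal E(\beta):=\exp\Big(\sum_h\int_0^1\beta_h\,dx_h-\tfrac12\|\beta\|^2\Big).
\]
This construction commutes with the shift and with changes of the parameter $\mathsf e$.

\begin{lemma}\label{drift}
Suppose that, under a probability measure $\K$, $x$ has conditional density $L$ given $\mathsf e$. Let $L'$ be another conditional density, and let $\beta,\beta'$ be the two drifts. For $t>0$, each of the following events has probability at most $e^{-t}$:
\begin{align}
&L'>e^tL;\label{d1}\\
&\log L>\|\beta\|^2+t;\label{d2}\\
&L'>0\ \text{ and }\ \|\beta-\beta'\|^2>4\log(L/L')+8t.\label{d3}
\end{align}
\end{lemma}

\begin{proof}
Where the densities are positive, we have
\[
\mathcal E(2\beta)=L^2e^{-\|\beta\|^2},\qquad \mathcal E\big(\tfrac12(\beta+\beta')\big)=\sqrt{LL'}\,e^{\|\beta-\beta'\|^2/8}.
\]
Stochastic exponentials are supermartingales. Stopping when one of the martingales involved reaches $1/j$, and using Fatou's lemma, we see that both functions have $\mu$-integral at most $1$ over the set where they are defined. So the three variables $L'/L$, $Le^{-\|\beta\|^2}$ and $\sqrt{L'/L}\,e^{\|\beta-\beta'\|^2/8}$ have $\K$-expectation at most $1$. Now apply Markov's inequality.
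\end{proof}

A nonzero drift has a location $p_\beta\in\operatorname{Prob}(G)$, defined by $p_\beta(h)=\|\beta_h\|^2/\|\beta\|^2$. It satisfies
\begin{equation}\label{location}
\|p_\beta-p_{\beta'}\|_1\le4\|\beta-\beta'\|/\|\beta\| .
\end{equation}
Where the drift is zero or undefined we choose $p_\beta$ arbitrarily. Below, $O(1)$ denotes a tight sequence of random variables.

\begin{corollary}\label{tight}
Let $(\K_n,C_n)$ be admissible and let $\mathsf e$ be an equivariant Borel map from $\Xi$ to a standard Borel $\Lambda$-space. Suppose that, under $\K_n$, $x$ has a conditional density $L_n$ given $\mathsf e$. Then
\[
\lim_{t\to\infty}\limsup_n\K_n(C_n\cap\{L_n>t\})=0 .
\]
\end{corollary}

\begin{proof}
Otherwise, after passing to a subsequence and shrinking $C_n$, we have $L_n>n$ on $C_n$ and $\inf_n\K_n(C_n)>0$. By \eqref{d2}, the drifts satisfy $\|\beta_n\|\to\infty$ in measure on $C_n$.

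Fix $\gamma\in\Lambda$. By \eqref{d1}, $L_n\circ\gamma^{-1}\le O(1)L_n$. Transporting this by $\gamma$ and using admissibility, we get $L_n\le O(1)\,L_n\circ\gamma$ on $C_n$. The conditional density $L_n\circ\gamma$ has drift $g^{-1}(\beta_n\circ\gamma)$. So \eqref{d3} gives $\|\beta_n\circ\gamma-g\beta_n\|=O(1)$ on $C_n$. By \eqref{location}, the maps $p_{\beta_n}$ contradict Proposition \ref{nolocation}.
\end{proof}

Next we recall how singularity is detected by finite data. Consider a probability measure on $V\times E$ whose first marginal is the given measure on $V$, and let $\rho$ be the law of $(z,\mathsf e)$. Let $\cS$ be a $\mu\otimes\rho$-null set carrying its singular part with respect to $\mu\otimes\rho$. Fix a directed generating family of finite partitions of $E$. An \emph{index} is a pair $i=(F,\alpha)$, where $F\subset G$ is finite and $\alpha$ belongs to this family. Let $L_i$ be the conditional density of $x|_F$ given $z$ and the cell $\alpha(\mathsf e)$. It exists because $\alpha$ is finite.

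\begin{lemma}\label{singular}
Along the directed set of indices, $L_i\to\infty$ in measure on $\cS$.
\end{lemma}

\begin{proof}
Call the measure $\K$, fix $t$, and let $f$ be a weak$^*$ cluster point of $1_{\{L_i\le t\}}$ in $L^\infty(\K)$. If $u\ge0$ is bounded and depends only on the data of some index $i_0$, then $\int_{\{L_i\le t\}}u\,d\K\le t\int u\,d(\mu\otimes\rho)$ for all $i\ge i_0$. Hence $f\K\le t\,\mu\otimes\rho$, and $f=0$ on $\cS$.
\end{proof}

\begin{theorem}\label{square}
Under $\PP$, $x$ is absolutely continuous given $(z,w')$.
\end{theorem}

\begin{proof}
We use the preceding notation with $\mathsf e=w'$, and with the finite partitions of $V$ that depend only on $z$ and finitely many paths $x_h$. Suppose that $\eps:=\PP(\cS)/4>0$. The set $\cS$ is $\Lambda$-invariant modulo null sets, since $\Lambda$ preserves both measure classes. By Lemma \ref{ergodic}, $G$ is ergodic on almost every fiber of $\Omega\to\Delta$, so membership in $\cS$ depends only on $y$. Let $\Omega_0\subseteq\Omega$ be the corresponding set.

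For a finite symmetric set $S\ni e$ and an index $i=(F,\alpha)$, put $Si=(SF,\bigvee_{s\in S}s\alpha)$.

\begin{claim}\label{growth}
There are $S$, $i$ and $c>0$ such that $\PP\big(\cS\cap\{\log L_{S^ji}\ge e^{cj}\}\big)\ge\eps/2$ for all large $j$.
\end{claim}

\noindent\emph{Proof of Claim \ref{growth}.} We first find $S$ and $n$ such that
\begin{equation}\label{onestep}
\PP\big(\log L_i>n,\ \log L_{Si}<(1+\tfrac1n)\log L_i\big)<\eps\quad\text{for every index }i .
\end{equation}
If there are none, take $S_n\uparrow G$ and indices $i_n$ violating \eqref{onestep} for $S_n^2$ and $n$. Let $C_n$ be the corresponding events and put $\ell_n=\log L_{i_n}$. Let $\beta_n$ and $\beta_n^+$ be the drifts of $L_{S_ni_n}$ and $L_{S_n^2i_n}$.

Fix $\gamma$ and let $n$ be large. Then $L_{i_n}\circ\gamma^{-1}$ is a conditional density depending only on the data of $S_ni_n$. By \eqref{d1} and the nonsingularity of $\gamma$,
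\[
\log L_{S_ni_n}\circ\gamma\ge\ell_n-O(1).
\]
Also $L_{S_ni_n}\circ\gamma$ depends only on the data of $S_n^2i_n$. So \eqref{d3} gives
\[
\|\beta_n^+-g^{-1}(\beta_n\circ\gamma)\|^2\le4\ell_n/n+O(1)\quad\text{on }C_n .
\]
Both estimates also hold for $\gamma=e$, and \eqref{d2} gives $\|\beta_n\|^2\ge\ell_n-O(1)$. Therefore the maps $p_{\beta_n}$ satisfy \eqref{equiv} for the admissible sequence $(\PP,C_n)$. This contradicts Proposition \ref{nolocation}, and proves \eqref{onestep}.

Put $\delta=\log(1+1/n)$ and fix $t\ge\max\{n,(\eps\delta)^{-1}\}$. By Lemma \ref{singular}, choose $i$ with $\PP(\cS\cap\{\log L_{i'}\le t\})<\eps$ for all $i'\ge i$. Let $\phi_j=\log\max\{\log L_{S^ji},t\}$. By \eqref{onestep}, $\phi_{j+1}-\phi_j\ge\delta$ on a subset of $\cS$ of measure at least $2\eps$. By \eqref{d1}, $\int(\phi_j-\phi_{j+1})_+\,d\PP\le1/t$. Hence
\[
\int_\cS\ \sum_{l<j}\min\{\phi_{l+1}-\phi_l,\delta\}\,d\PP\ge\eps\delta j .
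\]
The integrand is at most $\min\{\delta j,\phi_j\}$. So $\phi_j\ge\eps\delta j/2$ on a subset of $\cS$ of measure at least $\eps/2$. $\hfill\blacksquare$

\medskip
Embed $G$ in a two-generator group and let $|\cdot|$ be the restricted word length. The ball of radius $R$ has at most $5^R$ elements. Put $m_R(\omega)=\sum_{|k|\le R}r(k,\omega)\ge1$.

\begin{claim}\label{doubling}
There are $C>0$ and $R_n\to\infty$ such that the sets $\Omega_n=\{\omega\in\Omega_0: m_{4R_n}(\omega)\le C\,m_{R_n/2}(\omega)\}$, $n\geq 1$, satisfy $\inf_n\lambda(\Omega_n)>0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{doubling}.} Write $i=(F,\alpha)$. For large $j$, put $L=L_{S^ji}$, $R=e^{cj/2}$ and $N=|S|^j$. Regard $L$ as a function of $w$ and of a cell $a$ in a partition with at most $|\alpha|^N$ cells.

For fixed $z$, $a$ and $k\in G$, the event $\{\log L(kw,a)\ge R^2\}$ has $\mu$-measure at most $e^{-R^2}$, and it depends only on the coordinates in $k^{-1}S^jF$. Each of these windows meets at most $|S^jF|^2$ of the windows. Suppose that, for some $a$, the event occurs for at least $N|S^jF|^2$ elements $k$ with $|k|\le R$. Then it occurs for $N$ such elements with disjoint windows. By independence, this has probability at most
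\[
\big(|\alpha|\,5^R\,e^{-R^2}\big)^N\le5^{-R}.
\]
Let $U=\cS\cap\{\log L\ge R^2\}$. It follows that
\[
\int_Um_R(\omega)\,d\PP=\sum_{|k|\le R}\PP\big((k\omega,\omega')\in U\big)\le N|S^jF|^2+1 .
\]
The right side is polynomial in $R$. So there is a constant $C_1$ such that, for all large $j$, we have $m_R\le R^{C_1}$ on a subset of $\Omega_0$ of measure at least $\eps/4$.

Consider the radii $8^l\in[\sqrt R,R/4]$, whose number is comparable to $\log R$. On the subset just found, the product of the ratios $m_{4\cdot8^l}/m_{8^l/2}\ge1$ is at most $R^{C_1}$. So at each of its points at least half of these ratios are bounded by a constant $C$ independent of $j$. Hence one of the radii works on a set of measure at least $\eps/8$. $\hfill\blacksquare$

\medskip
Put $\chi_n(k)=(1-|k|/R_n)_+$ and $J_n(\omega)=\sum_k\chi_n(k)r(k,\omega)$. For $f\in L^1(\lambda)$ let
\[
T_nf(\omega)=\frac1{J_n(\omega)}\sum_k\chi_n(k)\,r(k,\omega)f(k\omega).
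\]
On $\Omega_n$ we have $J_n\ge m_{4R_n}/2C$. For $|k|\le2R_n$, the cocycle identity gives $r(k,\omega)\,m_{4R_n}(k\omega)\ge m_{2R_n}(\omega)$. A change of variables therefore yields, for $f\ge0$,
\begin{equation}\label{transport}
\int_{\Omega_n}\frac1{J_n(\omega)}\sum_{|k|\le2R_n}r(k,\omega)f(k\omega)\,d\lambda
\le2C\int f(\omega)\sum_{|k|\le2R_n}\frac1{m_{4R_n}(k\omega)}\,d\lambda\le2C\int f\,d\lambda .
\end{equation}
Translating $\chi_n$ on either side by a fixed element changes it by at most a constant times $1/R_n$. By \eqref{transport}, it follows that $\|T_nf\|_{L^1(\Omega_n)}\to0$ whenever $f=(f_0\circ g)\,r(g,\cdot)-f_0$ with $f_0\in L^1(\lambda)$. By Lemma \ref{ergodic} and the Hahn--Banach theorem, these functions span a dense subspace of $\ker\E_\Delta$. Thus
\begin{equation}\label{mean}
\|T_nf-\E_\Delta f\|_{L^1(\Omega_n)}\to0\quad\text{for all }f\in L^1(\lambda).
\end{equation}

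Let $\Xi=\Omega\times G$, with the action $\gamma(\omega,k)=(gv\omega,g'kg^{-1})$ and with $\omega'=k\omega$. Let $\K_n$ have density $\chi_n(k)r(k,\omega)/J_n(\omega)$ with respect to the product of $\lambda$ and counting measure, and put $C_n=\Omega_n\times G$. We check that this sequence is admissible. Condition (i) follows from \eqref{transport}. The cocycle identity gives
\[
\frac{r_n(\gamma,\omega,k)}{r^{(2)}(\gamma,\omega,k\omega)}
=\frac{\chi_n(g'kg^{-1})}{\chi_n(k)}\cdot\Big(\frac1{J_n(\omega)}\sum_l\chi_n(lg^{-1})\,r(l,\omega)\,r(v,l\omega)\Big)^{-1}.
\]
Both factors tend to $1$ in measure on $C_n$, by \eqref{transport}, \eqref{mean} and the identity $\E_\Delta(r(v,\cdot))=1$. This proves (ii).

Since $k$ is discrete, $x$ has a conditional density $L_n'$ given $(z,k)$ under $\K_n$. Let $a_0=\inf_n\lambda(\Omega_n)$. By Corollary \ref{tight}, choose $t>4/a_0$ with
\[
\limsup_n\K_n(C_n\cap\{L_n'>t\})<a_0/4 .
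\]
By Lemma \ref{singular}, choose an index $i'=(F',\alpha')$ such that the set $U'=\{L_{i'}>t^2\}\subseteq V\times V$ satisfies $\PP(\cS\setminus U')<a_0/4$. Since $U'$ is a finite union of rectangles, \eqref{mean} gives
\[
\liminf_n\K_n\big(C_n\cap\{(w,kw)\in U'\}\big)\ge3a_0/4 .
\]
On the other hand, for all $k$ outside a finite set, the cell $\alpha'(kw)$ does not depend on $x|_{F'}$. For such $k$ and any $z$ we get $\mu\{x:(w,kw)\in U'\}\le t^{-2}$. The $\K_n$-probability that $k$ lies in that finite set tends to zero, because $J_n\to\infty$ by Lemma \ref{ergodic}. So the last displayed limit is at most $a_0/4+1/t<a_0/2$, a contradiction.
\end{proof}

\section{Weak compactness}\label{sec:wc}

The next lemma is a local, operator form of the compression estimate \cite[Theorem 4.1]{Zh26}. As in that proof, the signs are revealed along a truncated martingale. We replace the tracial potential used there by an operator valued supermartingale, in the spirit of the barrier method of \cite{BSS12}. The resulting bound is pointwise over $\B$. This is essential, because the conditional measures of $\lambda$ on $Z$ may be singular.

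\begin{lemma}\label{barrier}
Let $G\curvearrowright\B$ be a trace preserving action on an abelian von Neumann algebra. Put $\tilde\B=\B\bar\otimes L^\infty(\{\pm1\}^G)$, with the uniform product measure, and let $b\in\tilde\B$ be the sign at $e$. Let $H\in\B$ be a self-adjoint contraction, let $a\in\B\rtimes G$ be positive and invertible, and let $\eps>0$, $T\in\mathbb N$. Then there is a self-adjoint contraction $f\in\tilde\B$ such that, inside $\tilde\B\rtimes G$,
\[
f\le a^{-1}+\eps\qquad\text{and}\qquad\E_\B|f-Hb|\le\frac2T+\frac{2T}\eps\,\E_\B(a).
\]
\end{lemma}

\begin{proof}
Take a large integer $m$ and put $\delta=1/m$, $R=m^{1/4}$, $n=Tm^2$. We may assume $\|a\|\le R$ and $\delta R\le1/2$. At each site of $G$ run an independent simple random walk with steps $\pm\delta$, and realize the sign at that site as the point where the walk leaves $(-1,1)$. Let $\delta b_1,\delta b_2,\dots$ be the steps at $e$, and let $\kappa$ be the exit time there, whose mean is $m^2$. Let $\B_j$ be generated by $\B$ and the first $j$ steps at all sites, and put $\cP_j=\B_j\rtimes G$.

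Starting from $a_0=a$ and $k_0=0$, define $a_j\in\cP_j$ and $k_j,H_j\in\B_j$ by
\begin{align*}
H_j&=H\,1_{\{\kappa>j\}}1_{\{k_j\le\eps\}},& d_j&=H_jb_{j+1},& k_{j+1}&=k_j+\delta^2\E_{\B_j}(a_j),\\
a_j'&=a_j+\delta\,a_jd_ja_j,& a_{j+1}&=\min\{a_j',R\}.
\end{align*}
The minimum is taken by functional calculus. All $a_j$ and $a_j'$ are positive and invertible. Since $\E_{\cP_j}(a_j')=a_j$, we have
\begin{equation}\label{super}
\E_{\cP_0}(a_j)\le a,\qquad\sum_j\tau(a_j'-a_{j+1})\le\tau(a).
\end{equation}
The Neumann series and functional calculus give
\[
(a_j')^{-1}\le a_j^{-1}-\delta d_j+\delta^2d_ja_jd_j+2\delta^3R^2,\qquad
a_{j+1}^{-1}\le(a_j')^{-1}+R^{-2}(a_j'-a_{j+1}).
\]
Steps at distinct sites are independent, so $\E_{\cP_j}(d_ja_jd_j)=H_j^2\E_{\B_j}(a_j)$. By the definition of $H_j$,
\[
\delta^2\sum_{j<n}H_j^2\E_{\B_j}(a_j)\le\eps+\delta^2R .
\]
The martingale $\delta^2\sum_{j<n}\big(d_ja_jd_j-H_j^2\E_{\B_j}(a_j)\big)$ has $L^2$-norm at most $\delta^2R\sqrt n$. Put $f_m=\delta\sum_{j<n}d_j$, a self-adjoint contraction. Summing the above inequalities, we obtain
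\[
0\le a_n^{-1}\le a^{-1}-f_m+\eps+e_m,\qquad
\|e_m\|_1\le\frac R{m^2}+\frac{R\sqrt T}m+\frac{2TR^2}m+\frac{\tau(a)}{R^2}\longrightarrow0 .
\]

We have $f_m=Hb$ outside $\{\kappa>n\}\cup\{k_n>\eps\}$, and $\E_\B(k_n)\le T\,\E_\B(a)$ by \eqref{super}. By Markov's inequality, $f_m$ satisfies the second inequality of the lemma. Finally, apply the conditional expectation onto $\tilde\B\rtimes G$, and let $f$ be a weak$^*$ cluster point of the elements $\E_{\tilde\B}(f_m)$. Both inequalities pass to the limit.
\end{proof}

Fix $s<1$. Let $\rho$ be a probability measure on $Z\times E$ with the given marginal on $Z$, and put $\mathcal C=L^\infty(E)$. We call
\[
\mathcal R_\rho=L^2(\M_s)\otimes_{L^\infty(Z)}L^2(\rho)
\]
the \emph{regular} $\M_s$-$\mathcal C$ bimodule. Every $\M_s$-$\mathcal C$ bimodule splits canonically into a part contained in a multiple of $\mathcal R_\rho$ and a \emph{singular part} disjoint from $\mathcal R_\rho$. The singular part is preserved by all bimodule endomorphisms. It is also preserved by every unitary that commutes with $\M_s$ and implements a transformation of $E$ fixing the class of $\rho$.

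\begin{theorem}\label{wandering}
Let $\W$ be a separable $\M$-$\mathcal C$ bimodule whose $\A$-$\mathcal C$ spectral measures are absolutely continuous with respect to $\mu\otimes\rho$. Let $q$ be the projection onto its singular part as an $\M_s$-$\mathcal C$ bimodule. Then
\begin{equation}\label{wander}
qmq=\E_{\M_s}(m)\,q\quad\text{for all }m\in\M .
\end{equation}
\end{theorem}

\begin{proof}
By disjointness and Kaplansky's density theorem, there are simple functions $a_n:E\to\M_s$ with $0\le a_n\le1$ which converge strongly to $1$ on $q\W$ and to $0$ on $\mathcal R_\rho$. In particular $\int\E_{L^\infty(Z)}(a_n)\,d\rho\to0$.

Let $\xi\in q\W$ be a unit vector. Fix $t\in[s,1)$, a self-adjoint contraction $H\in\A_t$, and a $\{\pm1\}$-valued function $b$ of mean zero of the increments of $x_e$ after time $t$. The translates of $b$ are independent signs, independent of $\A_t$. Apply Lemma \ref{barrier} over $\B=\A_t$ to each value of
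\[
a=\big(\eps+T^2(1-a_n)\big)^{-1}\le T^{-2}+\eps^{-1}a_n .
\]
We obtain simple functions $f_n:E\to\A$, bounded by $1$, such that
\[
f_n\le2\eps+T^2(1-a_n),\qquad\limsup_n\|f_n-Hb\|_{L^1(\mu\otimes\rho)}\le\frac2T+\frac2{\eps T}.
\]
The first inequality gives $\limsup_n\langle f_n\xi,\xi\rangle\le2\eps$. The spectral measure of $\xi$ is absolutely continuous, so letting $T\to\infty$ and then $\eps\to0$ gives $\langle Hb\,\xi,\xi\rangle\le0$. Replacing $H$ by $-H$, we get $\langle Hb\,\xi,\xi\rangle=0$. Since $q\W$ is $G$-invariant, the same holds at every site $h$.

Consider the probability measure on $V$ defined by $\xi$. An integrable function on a nonatomic space that is orthogonal to all signs of mean zero is constant. So, under this measure, for every $h$ and every $t\ge s$, the increments of $x_h$ after time $t$ are Brownian and independent of $\A_t$. In particular the $x_h$ are martingales after time $s$. By absolute continuity their covariations are $\delta_{h,h'}\,dt$. By L\'evy's characterization, the increments after time $s$ are jointly independent Brownian motions, independent of $\A_s$. This means that $\langle a\xi,\xi\rangle=\langle\E_{\A_s}(a)\xi,\xi\rangle$ for all $a\in\A$. Thus \eqref{wander} holds on $\A$, and it extends to $\M$ because $q$ commutes with every $u_g$.
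\end{proof}

Let $\cH_s=L^2(\M)\otimes_{\M_s}L^2(\M)$ and $e_s=\hat1\otimes\hat1\in\cH_s$. For $m\in\M$ we have
\begin{equation}\label{central}
\|me_s-e_sm\|^2=2\|m-\E_{\M_s}(m)\|_2^2\to0\quad\text{as }s\to1 .
\end{equation}
Let $\lambda_0$ be the law of $(z,y)$ under $\lambda$. When $Z$ is a point, the next theorem and \eqref{central} show that $\Gamma\curvearrowright\D$ is weakly compact.

\begin{theorem}\label{weakcompact}
Suppose that $\N\not\prec_\M\M_s$ for all $s<1$. Then each $\cH_s$, $s<1$, is contained as an $\M$-$\D$ bimodule in a multiple of $L^2(\M)\otimes_{L^\infty(Z)}L^2(\lambda_0)$.
\end{theorem}

\begin{proof}
We use the hypothesis through the following observation.

\begin{claim}\label{nowander}
If a projection $q$ on $L^2(\M)$ is $\M_s$-$\N$ bimodular and satisfies \eqref{wander}, then $q=0$.
\end{claim}

\noindent\emph{Proof of Claim \ref{nowander}.} Let $(b_j)$ be an orthonormal basis of bounded functions of the increments after time $s$. By \eqref{wander}, the $b_jq$ are partial isometries with orthogonal ranges. So the $\M_s$-dimension of $qL^2(\M)$ is $\sum_j\langle b_jqb_j^*\hat1,\hat1\rangle\le1$. Since $\N\not\prec_\M\M_s$, we get $q=0$. $\hfill\blacksquare$

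\medskip
Consider the $\M$-$\A$ bimodule $\W=L^2(\M)\otimes_\D L^2(\M)$. It is generated as an $\A$-$\A$ bimodule by the vectors $u_g\otimes u_k^*$, so its spectral measure class is that of the law of $(w,w')$ under $\PP$. Let $\rho$ be the law of $(z,w')$. By Theorem \ref{square}, we may apply Theorem \ref{wandering} to $\W$ and $\rho$.

The singular projection commutes with the $\D$-$\A$ endomorphisms of the second tensor factor, and with the right action of $\M$. By Lemma \ref{ergodic}, with left and right interchanged, these two algebras together generate the commutant of the left action of $\D$ on $L^2(\M)$. So the singular projection has the form $q\otimes1$, where $q$ is $\M_s$-$\D$ bimodular. It also commutes with the bimodule automorphisms $\xi\otimes\eta\mapsto\xi v\otimes v^*\eta$ for $v\in\Gamma$. Hence $q$ is right $\N$-modular, and Claim \ref{nowander} gives $q=0$. Inducing from $\M_s$ to $\M$, we obtain an inclusion of $\M$-$\A$ bimodules
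\begin{equation}\label{induced}
\cH_s\otimes_\D L^2(\M)\subseteq\big(L^2(\M)\otimes_{L^\infty(Z)}L^2(\rho)\big)^{\oplus\infty}.
\end{equation}

Let $\iota_s$ be the $\D$-$\D$ spectral measure of $e_s$, regarded as the law of a pair $(y'',y)$. Let $\K_s$ be the measure on $\Omega^{(2)}\times\Delta$ obtained from $\PP$ by sampling $y''$ given $y$ according to $\iota_s$. The $\K_s$-law of $(y'',w)$ is the average, with weights $c_g$, of the $\D$-$\A$ spectral measures of the vectors $e_s\otimes u_g^*$.

By Theorem \ref{square} and the symmetry of $\PP$, under $\rho$ the variable $x'$ is absolutely continuous given $(z,z')$. So the right side of \eqref{induced} embeds in a bimodule in which the right action of $L^\infty(X)$ takes place on a separate tensor factor $L^2(X,\mu)$. It follows that, under $\K_s$, $x$ has a conditional density $L'_s$ given $(z,y'')$.

Let $\Lambda$ act on $y''$ through $\Gamma$, and take $s_n\to1$. By \eqref{central}, $\|(v\times v)_*\iota_{s_n}-\iota_{s_n}\|\to0$ for every $v\in\Gamma$. Hence $(\K_{s_n},\Omega^{(2)}\times\Delta)$ is admissible, and the densities $L'_{s_n}$ are tight by Corollary \ref{tight}.

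Now let $L_i$ be the densities of Lemma \ref{singular} for the measure $\lambda$ on $V\times\Delta$. By \eqref{central}, $y$ and $y''$ lie in the same cell of any given finite partition with probability tending to $1$. Therefore, for every index $i$ and every $t>0$,
\[
\lambda(L_i>t^2)=\lim_n\K_{s_n}\big(L_i(w,y'')>t^2\big)\le\limsup_n\K_{s_n}(L'_{s_n}>t)+1/t .
\]
The right side does not depend on $i$ and tends to zero as $t\to\infty$. By Lemma \ref{singular}, $\lambda\ll\mu\otimes\lambda_0$.

We may therefore apply Theorem \ref{wandering} to the $\M$-$\D$ bimodule $L^2(\M)$ and the measure $\lambda_0$. The singular part is right $\Gamma$-invariant, so it vanishes by Claim \ref{nowander}. Inducing from $\M_s$ to $\M$ finishes the proof.
\end{proof}

\section{Proofs of the main results}

We first combine Theorem \ref{weakcompact} with a deformation argument of the type introduced in \cite{OP07,PV11}.

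\begin{theorem}\label{main}
Under the assumptions \eqref{standing}, we have $\N\prec_\M\M_s$ for some $s<1$.
\end{theorem}

\begin{proof}
Suppose not, so that Theorem \ref{weakcompact} applies. On $L^2(\M)\otimes_{L^\infty(Z)}L^2(\lambda_0)$, the left action of $\M$ and the right action of $\D$ generate
\[
\T=L^\infty(X\times Z\times\Delta,\mu\otimes\lambda_0)\rtimes G .
\]
Write $d^\circ$ for the central element of $\T$ corresponding to $d\in\D$. Each $v\in\Gamma$ defines an automorphism $\vartheta_v$ of $\T$, which fixes $\M$ and sends $d^\circ$ to $(vdv^*)^\circ$. We use the same letter for an automorphism and its standard implementation.

By Theorem \ref{weakcompact}, $e_s$ defines a normal state on $\T$ whose restriction to $\M$ is $\tau$. Let $\xi_s\in L^2(\T)_+$ be the vector implementing it. By \eqref{central} and the Powers--St\o rmer inequality, as $s\to1$,
\begin{equation}\label{almost}
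\|v\,\vartheta_v(\xi_s)\,v^*-\xi_s\|\to0\quad(v\in\Gamma),\qquad\|d\xi_s-d^\circ\xi_s\|\to0\quad(d\in\D).
\end{equation}

Let $X'$ be a second copy of $X$, and form $\tilde\M\supset\M$ and $\tilde\T\supset\T$ by replacing $X$ with $X'\times X$. Let $\alpha_t$ be the automorphism of $\tilde\T$ exchanging the increments of $x$ and $x'$ after time $t$. It commutes with the $\vartheta_v$, and it converges to the identity pointwise on $\tilde\M$ as $t\to1$. The vectors $\xi_s$ and $\vartheta_v(\xi_s)$ are left and right tracial on $\tilde\M$. Hence
\[
\|v\,\vartheta_v(\alpha_t\xi_s)\,v^*-\alpha_t\xi_s\|\le2\|\alpha_t(v)-v\|_2+\|v\,\vartheta_v(\xi_s)\,v^*-\xi_s\|\longrightarrow0\quad\text{as }s,t\to1 .
\]
Apply Lemma \ref{gap} to the components of $\alpha_t\xi_s$ in $L^2(\tilde\T)\ominus L^2(\T)=L^2_0(X')\otimes L^2(\T)$. It shows that they tend to zero. The component of $\alpha_t\xi_s$ in $L^2(\T)$ is $E_t\xi_s$, where $E_t$ is the projection integrating out the increments after time $t$. So there is $t<1$ such that $\|\xi_s-E_t\xi_s\|\le1/4$ for all $s\in[t,1)$.

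Let $u\in\D$ be a unitary. Since $u^\circ$ commutes with $E_t$, we have
\[
\|\E_{\M_t}(u)\|_2\ge\|\E_{\M_t}(u)E_t\xi_s\|=\|E_t(uE_t\xi_s)\|\ge\|E_t\xi_s\|-\tfrac14-\|u\xi_s-u^\circ\xi_s\| .
\]
Letting $s\to1$ and using \eqref{almost}, we get $\|\E_{\M_t}(u)\|_2\ge1/2$.

However, since $\D\not\prec_\M\A$, there are unitaries $u_n\in\D$ with $\|\E_\A(b^*u_na)\|_2\to0$ for all $a,b\in\M$. For $f,f'\in L^\infty(\lambda_0)$ we have
\[
|\langle u_n(a\otimes f)u_n^*,b\otimes f'\rangle|\le\|\E_{L^\infty(Z)}(b^*u_na)\|_2\,\|f\|_\infty\|f'\|_\infty\to0 .
\]
By Theorem \ref{weakcompact}, it follows that $\|\E_{\M_t}(u_n)\|_2^2=\langle u_ne_tu_n^*,e_t\rangle\to0$. This is a contradiction.
\end{proof}

\noindent\emph{Proof of Theorem \ref{E}.} Denote the given algebras by $\A^0=L^\infty(Z\times X_0^G)$, $\M^0=\A^0\rtimes G$ and $\Q=L^\infty(Z)\rtimes G$. Assume that $\D\not\prec_{\M^0}\A^0$.

Identify the Gaussian endpoint of a Brownian path with a point of $X_0\times[0,1]$. This embeds $\M^0$ in the algebra $\M$ of Section \ref{sec:gap}, in such a way that $\A^0$ depends only on $z$ and the endpoints $x_h(1)$. Moreover $\A=\A^0\bar\otimes L^\infty(X')$ for a Bernoulli shift $X'$. For contractions $a,a'\in L^\infty(X')$ and $m\in\M^0$, the Fourier expansion gives
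\[
\|\E_\A(ama')\|_2\le\|\E_{\A^0}(m)\|_2,\qquad\|\E_\Q(ama')\|_2\le\|\E_\Q(m)\|_2 .
\]
So $\D\not\prec_\M\A$, and it is enough to prove that $\N\prec_\M\Q$. Replace $\D$ by $\mathcal Z(\D'\cap\M)$, and choose a countable group $\Gamma$ of normalizers generating $\N$. Then \eqref{standing} holds. By Theorem \ref{main}, $\N\prec_\M\M_{1-1/n}$ for some $n$.

Cut $[0,1]$ into $n$ equal intervals, and call the family of increments over the $i$-th interval the $i$-th layer. Identify each layer with $(\{\pm1\}^{\mathbb N})^G$, and let $W_i$ be its group of Walsh functions. Let $\cP_i$ be generated by $\Q$ and all layers except the $i$-th. For finite $F\subset W_i$, let $\Pi_i^F$ be the projection onto the closed span of $F\cP_iF$. Consider the set of $\xi\in L^2(\M)$ such that
\[
\lim_F\ \sup_{u\in\mathcal U(\N)}\|u\xi-\Pi_i^F(u\xi)\|_2=0 .
\]
It is a closed subspace, invariant under left multiplication by $\N$ and under right multiplication by $G$, $L^\infty(Z)$ and all $W_j$. So it equals $q_iL^2(\M)$ for a projection $q_i\in\N'\cap\M$. Since $\N\prec_\M\cP_n$, the entries of an intertwiner show that $q_n\ne0$.

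By Lemma \ref{gap}, applied to $L^2_0(X')\otimes L^2(\M^0)$, we have $\N'\cap\M\subseteq\M^0$. The automorphisms that permute the layers fix $\M^0$ pointwise and permute the $q_i$. Hence all $q_i$ are equal to one projection $q\neq0$.

Each $\Pi_i^F$ projects onto a sum of some of the orthogonal subspaces $L^2(Z)b_1\cdots b_nu_g$, where $b_j\in W_j$. So these projections commute. For large finite sets $F_i\subset W_i$ and $F'=F_1\cdots F_n$, we obtain
\[
\sum_{b,b'\in F'}\|\E_\Q(b\,uq\,b')\|_2^2\ \ge\ \|\Pi_1^{F_1}\cdots\Pi_n^{F_n}(uq)\|_2^2\ \ge\ \tau(q)/2\quad\text{for all }u\in\mathcal U(\N).
\]
Thus $\N\prec_\M\Q$.

For the last assertion, take $Z$ trivial, $\N=L(\mathcal R)$, and a Cartan subalgebra $\D\subset\N$. A weakly null sequence of unitaries in $\A^0\subseteq\N$ shows that $\N\not\prec\eL(G)$. So $\D\prec_{\M^0}\A^0$. Since $\E_{\A^0}(uu_g)=\E_{\A^0}(u\,\E_\N(u_g))$ for $u\in\N$, we get $\D\prec_\N\A^0$. Hence these two Cartan subalgebras are unitarily conjugate in $\N$. \qed

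\medskip
\noindent\emph{Proof of Theorem \ref{A}.} Let $\D$ be a Cartan subalgebra of the $\mathrm{II}_1$ factor $\N=L^\infty(Y)\rtimes G$. We apply case (a) of Theorem \ref{E} and keep the notation of its proof. If $\D\prec_{\M^0}\A^0$, the Fourier coefficients show that $\D\prec_\N L^\infty(Y)$, and we are done.

Otherwise there are $0\ne b\in\mathbb M_{1,k}(\M^0)$ and $\theta:\N\to\mathbb M_k(\Q)$ with $ub=b\theta(u)$. The element $b_0=b-\E_\Q(b)$ satisfies $u_gb_0=b_0\theta(u_g)$. Since the Bernoulli shift is mixing,
\[
\|\E_\Q(b_0^*b_0)\|_2=\|\E_\Q(b_0^*u_gb_0)\|_2\to0\quad\text{as }g\to\infty .
\]
So $b$ has entries in $\Q$, and therefore $(a-\E_{L^\infty(Z)}(a))\,b=0$ for all $a\in L^\infty(Y)$. The function $\E_{L^\infty(Z)}(bb^*)$ is $G$-invariant, hence a positive constant. It follows that $a=\E_{L^\infty(Z)}(a)$ for all $a\in L^\infty(Y)$, contrary to the hypothesis. \qed

\medskip
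\noindent\emph{Proof of Corollary \ref{B}.} For (1), take $Z$ trivial. For (2), take $Y=Z\times X$, which is free because $X$ is.

For (3), let $Z=K^G$ carry the Gibbs measure. Choose a finite symmetric set $S\not\ni e$ such that the conditional law of $z_h$ depends only on $z|_{hS}$. The conditional probabilities are bounded below, so the action is free. Let the Bernoulli shift $X$ attach two independent uniform labels to each site. Select those $h$ whose first label is smaller than all first labels in $hS$. At each selected site, use the second label to resample $z_h$ from its conditional law.

No two selected sites interact. So, given the first labels, this operation is a limit of successive one-site resamplings, each of which preserves the Gibbs measure. We obtain a factor map from $Z\times X$ onto a copy $Y$ of the Gibbs action. By strict positivity it is not a function of $z$, and Theorem \ref{A} applies. \qed

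\medskip
\noindent\emph{Proof of Corollary \ref{C}.} If one of the two entropies is positive, the corresponding action has a Bernoulli direct factor. By Corollary \ref{B}(2) the two actions are then orbit equivalent, and \cite{BTD18} applies. \qed

\medskip
\noindent\emph{Proof of Corollary \ref{D}.} Put $\A=L^\infty(X)$. Since $G$ is icc, B.~H.~Neumann's covering lemma gives $g_n\in G$ such that $g_nsg_n^{-1}\to\infty$ and $g_n^{-1}sg_n\to\infty$ for all $s\ne e$. For $m\in\A\rtimes G$ write $m_n=u_{g_n}mu_{g_n}^*$. If $p,m,m'\in\A\rtimes G$ are orthogonal to $\eL(G)$ and $f\in\A\rtimes G$, then
\begin{equation}\label{limit}
\tau\big(p^*m_nf(m_n')^*\big)\to\tau\big(\E_\A(m)\E_\A(m')^*\big)\,\tau\big(p^*\E_\A(f)\big).
\end{equation}
By Kaplansky's theorem it suffices to check this for $m=au_s$, $m'=a'u_{s'}$, $f=bu_t$ and $p=cu_k$, where $a,a',b,c$ are cylinder functions and $a,a',c$ have mean zero. Put $s_n=g_nsg_n^{-1}$ and $s_n'=g_ns'g_n^{-1}$, and let $\sigma$ denote the action on $\A$. The left side vanishes unless $s_nt=ks_n'$, in which case it equals
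\[
\tau\big(\bar c\;\sigma_{g_n}(a)\,\sigma_{s_n}(b)\,\sigma_{kg_n}(\bar a')\big).
\]
If $s\ne e$, then $\bar c$ is eventually independent of the other factors, and the trace is zero. If $s=e$, then for large $n$ we must have $s'=e$ and $t=k$, and the trace is $\tau(\bar cb)\,\tau(a\,\sigma_{g_n^{-1}kg_n}(\bar a'))$. This is eventually zero unless $k=e$, which proves \eqref{limit}.

Choose $m=m'\in\N\ominus\eL(G)$ with $\E_\A(m)\ne0$. For $f\in\N$, \eqref{limit} shows that any weak cluster point of $m_nfm_n^*$ equals $\|\E_\A(m)\|_2^2\,\E_\A(f)$ modulo $\eL(G)$. So $\E_\A(\N)\subseteq\N$, and $\N=L^\infty(Y)\rtimes G$ where $L^\infty(Y)=\N\cap\A$.

The factor $Y$ is nontrivial and mixing, hence nonatomic. Mixing also implies that the measure of $\operatorname{Fix}_Y(g)$ tends to zero as $g\to\infty$. This measure is constant on conjugacy classes, so $Y$ is free. Corollary \ref{B}(1) completes the proof. \qed

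\begin{thebibliography}{BTD18}

\bibitem[BSS12]{BSS12} J. Batson, D. Spielman and N. Srivastava, \emph{Twice-Ramanujan sparsifiers}, SIAM J. Comput. 41 (2012).

\bibitem[BIP18]{BIP18} R. Boutonnet, A. Ioana and J. Peterson, \emph{Properly proximal groups and their von Neumann algebras}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem[BTD18]{BTD18} L. Bowen and R. Tucker-Drob, \emph{Superrigidity, measure equivalence, and weak Pinsker entropy}, arXiv:1805.03552.

\bibitem[BO08]{BO08} N. Brown and N. Ozawa, \emph{C$^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem[CD20]{CD20} I. Chifan and S. Das, \emph{Rigidity results for von Neumann algebras arising from mixing extensions of profinite actions of groups on probability spaces}, Math. Ann. 378 (2020).

\bibitem[CF26]{CF26} I. Chifan and Z. Flood, \emph{Intermediate subalgebras of cross-product von Neumann algebras arising from weakly compact actions}, arXiv:2610.33320.

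\bibitem[Fo85]{Fo85} H. F\"ollmer, \emph{An entropy approach to the time reversal of diffusion processes}, Lect. Notes Control Inf. Sci. 69, Springer, 1985.

\bibitem[OP07]{OP07} N. Ozawa and S. Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra}, Ann. of Math. 172 (2010).

\bibitem[OP08]{OP08} N. Ozawa and S. Popa, \emph{On a class of $\mathrm{II}_1$ factors with at most one Cartan subalgebra, II}, Amer. J. Math. 132 (2010).

\bibitem[Pac85]{Pac85} J. Packer, \emph{Point spectrum of ergodic abelian group actions and the corresponding group-measure factors}, Pacific J. Math. 119 (1985).

\bibitem[Po01]{Po01} S. Popa, \emph{On a class of type $\mathrm{II}_1$ factors with Betti numbers invariants}, Ann. of Math. 163 (2006).

\bibitem[Po03]{Po03} S. Popa, \emph{Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I}, Invent. Math. 165 (2006).

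\bibitem[Po05]{Po05} S. Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. 170 (2007).

\bibitem[Po06]{Po06} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Po13]{Po13} S. Popa, \emph{Some open problems in W$^*$-rigidity}, problem list, Paris, June 2013.

\bibitem[PV11]{PV11} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of free groups}, Acta Math. 212 (2014).

\bibitem[PV12]{PV12} S. Popa and S. Vaes, \emph{Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of hyperbolic groups}, J. Reine Angew. Math. 694 (2014).

\bibitem[RY99]{RY99} D. Revuz and M. Yor, \emph{Continuous martingales and Brownian motion}, third edition, Springer, 1999.

\bibitem[Zh26]{Zh26} Y. Zhao, \emph{A proof of Popa's conjecture on Cartan subalgebras in Bernoulli crossed products}, arXiv:2612.20870.

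\end{thebibliography}

\end{document}
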